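\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title{Existence and uniqueness of convex central configurations of many bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study convex central configurations of the planar Newtonian $n$-body problem. We prove that there is $\delta>0$ such that, if $n$ is large and no mass exceeds $n^\delta$ times the average mass, then every cyclic ordering of the bodies is realized by exactly one convex central configuration. Thus the statement of the Sim\'o--Yoccoz conjecture holds for $n$ bodies for all but a vanishing proportion of the masses. We also prove that, for every $n\ge5$, uniqueness fails on an open set of masses.
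\end{abstract}

\tableofcontents

\section{Introduction}

A {\it central configuration} (c.c.) of the Newtonian $n$-body problem is an arrangement of point masses whose accelerations point to the center of mass and are proportional, with a common factor, to the distances from it. The planar ones are the shapes that can rotate rigidly. Moulton \cite{Moulton} showed that every ordering of the masses on a line gives exactly one c.c. Away from the line, even finiteness is a difficult problem \cite{HM,AK}, and exact counts are rare.

The natural planar counterpart of an ordering on a line is a cyclic ordering on a convex curve. We call a planar configuration {\it convex} if it is not collinear and all the bodies lie on the boundary of their convex hull. We call it {\it strictly convex} if, in addition, each body is a vertex of the hull. Configurations are counted up to similarity, and cyclic orderings up to reversal.

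\begin{question}
Given $n$ positive masses and a cyclic ordering, is there exactly one convex central configuration with that ordering?
\end{question}

For four bodies, existence is due to MacMillan and Bartky \cite{MB}, see also \cite{Xia04}. Uniqueness is the Sim\'o--Yoccoz conjecture, Problem 10 in \cite{ACS}. It was first obtained under restrictions on the masses (see \cite{AFS}) or on the shape. In particular, Santoprete \cite{San} proved it for co-circular configurations by means of Morse theory. The full four-body conjecture was recently proved by Tomar \cite{Tomar}.

Much less is known for $n\ge5$. Chen and Hsiao found convex c.c.'s that are not strictly convex \cite{CH12}, and studied the geometry of strictly convex pentagons \cite{CH18}. Xiao \cite{Xiao} proved existence and uniqueness of the strictly convex c.c. of five bodies when one mass is much larger than the others. Equal masses have been classified, with computer assistance, for $n=5,6,7$ \cite{MZ}. For arbitrary $n$, Cors, Hall and Roberts \cite{CHR} showed that equal masses form a regular polygon if they are assumed to lie on a circle around the center of mass. As far as we know, the Question has not been answered for large $n$ even when the masses are equal.

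Our main result gives a positive answer for all large $n$ and for most masses.

\begin{theorem}\label{thm:main}
There are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $m_1,\dots,m_n$ be positive masses such that
\begin{equation}\label{eq:hyp}
\max_i m_i\le n^{\delta}\,\frac{m_1+\dots+m_n}{n}.
\end{equation}
Then there is exactly one convex central configuration for each cyclic ordering of the bodies. It is strictly convex and nondegenerate.
\end{theorem}

The theorem assumes no symmetry and no lower bound on the masses. The constants come from a compactness argument, and we do not estimate them.

\begin{corollary}\label{cor}
Let $n\ge n_0$.
\begin{enumerate}
\item There are exactly $(n-1)!/2$ convex central configurations for all masses in the simplex $\sum m_i=1$ outside a set of relative volume at most $n\exp(-n^\delta/2)$.
\item The regular polygon is the only convex central configuration of $n$ equal masses.
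\end{enumerate}
\end{corollary}

Our second result shows that a restriction on the masses is necessary, so that four is the largest number of bodies for which the answer is always positive.

\begin{theorem}\label{thm:counter}
For every $n\ge5$ there is a nonempty open set of masses admitting two inequivalent strictly convex central configurations with the same cyclic ordering.
\end{theorem}

The proofs in \cite{San,Tomar} rest on showing that the relevant critical points are local minima. That approach cannot give Theorem \ref{thm:main}, because the regular polygon is not a local minimum when $n$ is large \cite{Woerner}. We use instead the logarithmic divergence of the self-attraction of a curve. A long chain of bodies behaves like a string whose tension is $\log n$ times the square of its density. For equal masses on a line, the limiting density was studied by Buck \cite{Buck}. We show that the only convex equilibrium of this string is a circle. The delicate case is that of a polygon collapsing onto a segment, where the attraction between its two sides has to be taken into account. We then compare two c.c.'s near the circle directly. Existence follows by continuation in the masses, as in \cite{Tomar,Xiao}.

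In Section 2 we set up the equations. In Section 3 we prove the relation between tension and density. In Section 4 we show that convex c.c.'s with many bodies are nearly circular. Section 5 contains the proof of Theorem \ref{thm:main}, and Section 6 that of Theorem \ref{thm:counter}.

\section{Central Configurations of the planar $n$-body problem}

Let $q_1,\dots,q_n\in\mathbb R^2$ be distinct points, and put $r_{ij}=|q_j-q_i|$. They form a c.c. with center of mass at the origin if
\begin{equation}\label{eq:cc}
\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3}=-\lambda q_i,\qquad i=1,\dots,n .
\end{equation}
In that case the potential $U=\sum_{i<j}m_im_j/r_{ij}$ equals $\lambda\sum m_i|q_i|^2$. We write $z^\perp$ for the rotation of $z$ by $\pi/2$, and $z\times z'=z^\perp\cdot z'$.

A c.c. is {\it nondegenerate} if the kernel of the linearization of \eqref{eq:cc}, with $\lambda$ and the masses fixed, is spanned by the infinitesimal rotation $(q_i^\perp)$. The implicit function theorem then applies modulo rotations. One imposes a linear condition fixing the rotation and adds a term $\nu q_i^\perp$, with $\nu$ unknown, to the equations. Since the total torque vanishes identically, every solution has $\nu=0$.

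We will use four consequences of \eqref{eq:cc}. Put
\[
\omega_{ij}=\frac{m_im_j}{\lambda r_{ij}^3}.
\]
Let $x$ and $v$ be linear functions on $\mathbb R^2$, with values $x_i$ and $v_i$ at $q_i$. Then $\sum_j\omega_{ij}(x_j-x_i)=-m_ix_i$, and likewise for $v$. Hence, for arbitrary numbers $g_i$,
\begin{gather}
\sum_{i<j}\omega_{ij}(x_j-x_i)(g_j-g_i)=\sum_i m_ix_ig_i,\label{eq:weak}\\
\sum_{i<j}\omega_{ij}(x_iv_j-x_jv_i)(g_j-g_i)=0.\label{eq:torque}
\end{gather}
In particular, if $t$ is not one of the $x_i$,
\begin{equation}\label{eq:cut}
\sum_{x_i<t<x_j}\omega_{ij}(x_j-x_i)=\sum_{x_j>t}m_jx_j .
\end{equation}
Finally, if $D$ is an affine function with $D(q_i)=0$, then
\begin{equation}\label{eq:support}
\sum_{j\ne i}\frac{m_jD(q_j)}{r_{ij}^3}=\lambda D(0).
\end{equation}
When $D=0$ is a supporting line of the configuration, all the terms in \eqref{eq:support} have the same sign.

In Sections 3--5 the total mass is $1$, and $L=\log n$.

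\begin{definition}
A sequence of systems of $n$ positive masses, with $n\to\infty$, is {\it admissible} if $\max_i m_i=n^{-1+o(1)}$. A c.c. is {\it normalized} if $\max_i|q_i|=1$.
\end{definition}

All limits are taken along an admissible sequence, and we often omit the index $n$. In inequalities, $c$ and $C$ denote positive constants independent of $n$.

\section{Tension and density of a chain}

A {\it chain} is a subset of the bodies, placed at points $s_i$ of the real line. Its mass distribution is $\mu_n=\sum m_i\delta_{s_i}$. Its {\it tension} at an unoccupied point $s$ and its {\it energy} in an interval $I$ are
\[
T(s)=\sum_{s_i<s<s_j}\frac{m_im_j}{(s_j-s_i)^2},\qquad
E(I)=\sum_{\substack{s_i<s_j\\ s_i,s_j\in I}}\frac{m_im_j}{s_j-s_i}.
\]
Thus $E(I)$ is the integral over $I$ of the part of $T$ that comes from pairs in $I$. In Lemmas \ref{lem:energy} and \ref{lem:density} the $s_i$ are distinct.

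\begin{lemma}\label{lem:energy}
Let $I$ be an interval of length $\ell$ and mass $M$.
\begin{enumerate}
\item[(a)] $E(I)\le M\,(\log(2n)\,\sup_IT)^{1/2}$.
\item[(b)] If $M=n^{-o(1)}$, then $E(I)\ge(1-o(1))LM^2/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the bodies in $I$ from left to right. Divide $[0,M]$ into consecutive intervals $A_i$ of lengths $m_i$, with midpoints $\theta_i$. For $i<j$ put $\theta_{ij}=\theta_j-\theta_i$ and $s_{ij}=s_j-s_i$, and let $S=\sum_{i<j}m_im_j/\theta_{ij}$.

(a) By convexity, $m_j/\theta_{ij}\le\int_{A_j}dt/(t-\theta_i)$. Therefore
\[
S\le\sum_i m_i\log(2M/m_i)\le M\log(2n).
\]
Writing $\theta_{ij}$ as a sum of consecutive differences gives $\sum m_im_j\theta_{ij}/s_{ij}^2\le M\sup_IT$. By the Cauchy--Schwarz inequality, $E(I)^2$ is at most the product of these two sums.

(b) Discard the bodies lighter than $M/(nL)$. This does not increase $E(I)$, and it changes $M$ by a factor $1-o(1)$. The smallest and the largest remaining masses, $m_*$ and $m^*$, are both $n^{-1+o(1)}$. For $(t,t')\in A_i\times A_j$ we have $\theta_{ij}\le t'-t+m^*$, so that
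\[
S\ge\int_{m^*}^M\frac{M-t}{t+m^*}\,dt=(1-o(1))LM .
\]
Next, fix $k$. We have $m_km_{k+1}/\theta_{k,k+1}^2\le1$. For every other pair with $i\le k<j$ we have $t'-t\ge m_*$ on $A_i\times A_j$, and convexity bounds $m_im_j/\theta_{ij}^2$ by the integral of $(t'-t)^{-2}$ over this rectangle. Thus
\[
\sum_{i\le k<j}\frac{m_im_j}{\theta_{ij}^2}\le1+\log(1/m_*)=(1+o(1))L .
\]
Multiplying by $s_{k,k+1}$ and summing gives $\sum m_im_js_{ij}/\theta_{ij}^2\le(1+o(1))L\ell$. We conclude with $S^2\le E(I)\sum m_im_js_{ij}/\theta_{ij}^2$.
\end{proof}

\begin{lemma}\label{lem:density}
Suppose that $T/L$ converges locally uniformly to a continuous function $f$ on an open interval $\Omega$. If intervals $I_n$ shrink to $s_0\in\Omega$ and $|I_n|=n^{-o(1)}$, then
\[
\mu_n(I_n)/|I_n|\longrightarrow\sqrt{f(s_0)}.
\]
\end{lemma}

Since the $I_n$ are arbitrary, the convergence is uniform on compact subsets of $\Omega$, and longer intervals can be treated by subdivision. In particular $\mu_n\to\sqrt f\,ds$ weakly on $\Omega$.

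\begin{proof}
Put $\ell=|I_n|$ and $M=\mu_n(I_n)$. We have $E(I_n)\le(f(s_0)+o(1))L\ell$. Lemma \ref{lem:energy}(b), applied along any subsequence on which $M/\ell$ stays away from zero, gives $\limsup M/\ell\le\sqrt{f(s_0)}$.

Fix $0<\eta<1/2$. By the upper bound just proved and subdivision, $\mu_n(I)\le C|I|$ for all intervals $I$ of length at least $\eta\ell$ in a fixed neighborhood of $s_0$. Let $s\in I_n$ be at distance at least $\eta\ell$ from the ends of $I_n$. A pair that contributes to $T(s)$ and does not lie in $I_n$ has length at least $\eta\ell$. For $d\ge\eta\ell$, the pairs of length between $d$ and $2d$ contribute at most $\mu_n([s-2d,s+2d])^2/d^2\le C$. Those longer than $1$ contribute at most $1$. The total is $O(\log(1/\ell))=o(L)$. Hence
\[
E(I_n)\ge(1-2\eta)(f(s_0)-o(1))L\ell .
\]
If $f(s_0)>0$, Lemma \ref{lem:energy}(a) now gives $\liminf M/\ell\ge(1-2\eta)\sqrt{f(s_0)}$. Let $\eta\to0$.
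\end{proof}

The next lemma will prevent a few light bodies from lying far from the rest. Part (b) is an iteration of De Giorgi type.

\begin{lemma}\label{lem:tail}
\begin{enumerate}
\item[(a)] If a chain has total mass $M$, every interval of length $\ell$ contains an unoccupied point $s$ with $T(s)\le C_0LM^2/\ell^2$, where $C_0$ is an absolute constant.
\item[(b)] Let $M(t)=\mu_n((t,\infty))$, and fix $t_0$ and $c,\eta>0$. Suppose that $M(t_0)\to0$ and that $T(t)\ge cLM(t)$ on $(t_0,t_0+2\eta)$. Then $M(t_0+2\eta)=0$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the Hardy--Littlewood maximal inequality, all $s$ outside a set of measure $\ell/2$ satisfy $\mu_n([s-d,s+d])\le CMd/\ell$ for every $d>0$. The points within $\ell/(8n)$ of a body have measure at most $\ell/4$. Choose $s$ outside both sets. The pairs contributing to $T(s)$ that are shorter than $\ell$ fall into $O(L)$ dyadic classes of lengths, and each class contributes at most $CM^2/\ell^2$. The remaining pairs contribute at most $M^2/\ell^2$.

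(b) Put $a_k=2^{-k}\eta$, $t_{k+1}=t_k+a_k$, $M_k=M(t_k)$ and $B=\max(1,32C_0/c)$. We claim that, for large $n$,
\begin{equation}\label{eq:iteration}
M_k\le B^{-1}e^{-2^k}a_k^2\qquad\text{for all }k\ge0 .
\end{equation}
This holds for $k=0$. Assume it up to $k$. By (a), there is $t\in(t_k+a_k/2,t_{k+1})$ at which the pairs in $(t_k,\infty)$ contribute at most $4C_0LM_k^2/a_k^2$ to the tension. The other pairs contribute at most
\[
M(t)\sum_{s_i\le t_k}\frac{m_i}{(t-s_i)^2}
\le M(t)\Big(\frac4{\eta^2}+16\sum_{l<k}\frac{M_l}{a_l^2}\Big)
\le M(t)\Big(\frac4{\eta^2}+16\Big).
\]
For large $n$, independently of $k$, this is at most $cLM(t)/2$. Thus $M_{k+1}\le M(t)\le(8C_0/c)M_k^2/a_k^2$, which proves \eqref{eq:iteration} for $k+1$. Now let $k\to\infty$.
\end{proof}

\section{Convex Central Configurations with many bodies}

In this section we consider normalized convex c.c.'s for an admissible sequence of masses. We denote their convex hulls by $K_n$.

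\begin{proposition}\label{prop:circle}
The sets $K_n$ converge to the unit disc in the Hausdorff metric, and $\lambda/L\to1/(2\pi)$. Any arc of $\partial K_n$ of length $\ell=n^{-o(1)}$ carries mass $(1+o(1))\ell/(2\pi)$.
\end{proposition}

It is enough to prove this along a subsequence of an arbitrary subsequence, so we extract subsequences freely. We may assume that $K_n$ converges to a compact convex set $K$, and that $\sum m_i\delta_{q_i}$ converges weakly to a probability measure $\mu$ with barycenter $0$.

\begin{lemma}\label{lem:apriori}
We have $cL\le\lambda\le CL$. The measure $\mu$ has no atoms, and $K$ is the convex hull of its support.
\end{lemma}

\begin{proof}
Suppose that a fixed disc of radius $\varrho$ contains mass $M\ge c$. The bodies in it lie on a convex curve, or a segment, of length at most $2\pi\varrho$. Straightening this curve does not decrease their distances. By Lemma \ref{lem:energy}(b),
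\begin{equation}\label{eq:disc}
\lambda\ge U\ge(1-o(1))\frac{LM^2}{2\pi\varrho}.
\end{equation}
Taking the unit disc, we get $\lambda\ge cL$.

Project the bodies orthogonally onto a line through the origin. By \eqref{eq:cut}, the resulting chain satisfies
\begin{equation}\label{eq:projection}
T(t)\ge\lambda\,t\,M(t)\qquad(t>0).
\end{equation}
If a point of $K$ were outside the convex hull of $\operatorname{supp}\mu$, a separating direction would contradict Lemma \ref{lem:tail}(b). So $K$ equals this hull.

Since $K$ contains a unit vector, there is a direction in which $M(1/2)\ge c$. Lemma \ref{lem:tail}(a) on $(1/4,1/2)$ and \eqref{eq:projection} give $\lambda\le CL$. Then \eqref{eq:disc} excludes atoms.
\end{proof}

We may therefore assume that $L/\lambda\to\kappa\in(0,\infty)$. For a fixed $\eta>0$, the pairs with $r_{ij}\ge\eta$ satisfy $\omega_{ij}\le m_im_j/(\lambda\eta^3)$, so they do not contribute to the limit of our sums. We will repeatedly discard them, let $n\to\infty$, and then let $\eta\to0$.

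\begin{lemma}\label{lem:fat}
If $K$ has nonempty interior, the conclusions of Proposition \ref{prop:circle} hold.
\end{lemma}

\begin{proof}
The origin is interior to $K$, since a supporting line through the barycenter would carry all of $\mu$. Hence the arclength distance $d_{ij}$ along $\partial K_n$ satisfies $d_{ij}\le Cr_{ij}$. The counterclockwise arclength parametrizations of $\partial K_n$ converge to such a parametrization $\Gamma$ of $\partial K$. Since limits of supporting lines are supporting lines, we have the following fact.

\begin{itemize}
\item[(F)] If arcs of $\partial K_n$ shrink to a point where $K$ has a unique supporting line, then their tangent directions and their chord directions converge to the tangent direction of $\Gamma$ at that point.
\end{itemize}

Join each pair of bodies by a shortest arc of $\partial K_n$, oriented counterclockwise from $i$ to $j$. Define
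\[
p_n(s)=\sum_{\text{arcs }ij\text{ containing }s}\omega_{ij}(q_j-q_i).
\]
This is a step function, and by \eqref{eq:cc} its jump at body $k$ is $-m_kq_k$. Moreover $\int|p_n|\,ds\le CU/\lambda\le C$. As $\mu$ has no atoms, we may assume that $p_n$ converges uniformly to a continuous function $p$, with $dp=-\Gamma\,d\mu$. By (F), $p=|p|\Gamma'$ almost everywhere. It follows that $J=\Gamma\times p$ is constant.

Put $h=\Gamma\times\Gamma'\ge c$, so that $J=|p|h$. If $J=0$, then $p=0$ and $\Gamma\,d\mu=0$, which is impossible. Thus $p$ never vanishes, and $\Gamma$ is of class $C^1$. Now (F) applies at every point. It shows that the chain obtained by cutting $\partial K_n$ at any point and straightening it satisfies $T/\lambda\to|p|$, locally uniformly away from the cut. By Lemma \ref{lem:density},
\[
d\mu=\rho\,ds,\qquad |p|=\kappa\rho^2,\qquad p'=-\rho\,\Gamma .
\]
So $\Gamma$ is smooth, and its curvature is $\rho h/|p|=h^{3/2}/A$, where $A=\sqrt{\kappa J}$.

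As a function of the normal angle, $h$ is the support function of $K$. It therefore satisfies
\[
h''+h=Ah^{-3/2}.
\]
This equation is covered by the classification of Andrews \cite{Andrews}, but a short argument suffices here. The function $g=(h^2)'$ satisfies
\begin{equation}\label{eq:g}
g''+4g=\tfrac32Ah^{-5/2}g .
\end{equation}
By the four-vertex theorem, $g$ has at least four zeros in a period. Hence it vanishes at both ends of an interval of length at most $\pi/2$. On this interval Wirtinger's inequality gives $\int g'^2\ge4\int g^2$, while \eqref{eq:g} gives $4\int g^2-\int g'^2=\frac32A\int h^{-5/2}g^2$. Thus $g=0$ on the interval, and then everywhere by \eqref{eq:g}.

It follows that $\Gamma$ is the unit circle and $\rho=1/(2\pi)$. The curvature formula gives $|p|=\rho$, so $\kappa=2\pi$. The statement about arcs follows from Lemma \ref{lem:density}.
\end{proof}

It remains to show that $K$ is not a segment. The following lemma supplies the final contradiction.

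\begin{lemma}\label{lem:ode}
Let $R=1-x^2$ and $B\ge0$. The equation
\begin{equation}\label{eq:W}
-(R^2W')'+\frac{BR^2}{W}=4RW
\end{equation}
has no bounded, positive, concave solution on $(-1,1)$.
\end{lemma}

\begin{proof}
Such a solution satisfies $|W'|\le C/(1-|x|)$. Hence $J=R^2(W-xW')$ tends to zero at $\pm1$. By \eqref{eq:W}, $J'=-BxR^2/W$. Concavity implies that $W-xW'\ge W(0)$, and that $G=W/(1-x)$ is nondecreasing. For $0<x<1$ we obtain
\[
J(x)=B\int_x^1\frac{tR^2}{W}\,dt\le\frac{2B(1-x)^2}{G(x)},
\]
and therefore
\[
0<W(0)\le W-xW'\le\frac{2B}{(1+x)^2G(x)} .
\]
So $G$ has a finite limit $A>0$ at $1$. Then $W\to0$ and, by concavity, $W'\to-A$. The last inequality gives $A^2\le B/2$. Arguing in the same way at $-1$, we find
\[
W^2\le\tfrac12B(1-|x|)^2 .
\]
Multiply \eqref{eq:W} by $R$ and integrate by parts twice. The result is
\[
\int_{-1}^1\frac RW\Big(BR^2-(2+6x^2)W^2\Big)\,dx=0 .
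\]
But $1+3x^2<(1+|x|)^2$ for $0<|x|<1$, so the integrand is positive there.
\end{proof}

\begin{lemma}\label{lem:thin}
The set $K$ is not a segment.
\end{lemma}

\begin{proof}
Suppose it is. Rotate each configuration so that a diameter of $K_n$ is horizontal. Then $K=[a,b]\times\{0\}$, and the height $\varepsilon$ of $K_n$ tends to zero. We use the coordinates $x$ and $Y=y/\varepsilon$. In them, $K_n$ has area at least $1/2$. It is bounded by the graphs of a concave function $Y_n^+$ and a convex function $Y_n^-$, with $|Y_n^\pm|\le1$. These functions have locally bounded slopes on $(a,b)$, and we may assume that they converge locally uniformly to $Y^\pm$. The function $W=Y^+-Y^-$ is concave and positive on $(a,b)$.

The bodies on the two graphs, placed at their abscissas, form the {\it upper} and the {\it lower} chain. Each end of the diameter is assigned to one of them. Let $\mu^\pm$ be their limiting mass distributions. Call a pair {\it short} if $|x_j-x_i|\le\eta$. The estimates below are uniform on compact subintervals of $(a,b)$, for small $\eta$, with constants independent of $\eta$.

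\medskip\noindent{\it Step 1: the densities of the two chains.}
Apply \eqref{eq:support} at body $i$, taking for $D$ the distance in the $Y$ direction to a supporting line at that body. Then $0\le D\le C$ on $K_n$, and $D\ge c$ at the nearby bodies of the other chain. Thus
\begin{equation}\label{eq:cross}
\sum_{\substack{j\text{ in the other chain}\\ |x_j-x_i|\le\eta}}\frac{m_j}{r_{ij}^3}\le C\lambda .
\end{equation}
The horizontal acceleration of body $i$ due to the other chain is therefore at most $C\eta\lambda+\eta^{-2}$. Since $\eta$ is arbitrary, it is $o(\lambda)$.

Let $\tau_n^\pm(t)$ be the part of the left side of \eqref{eq:cut} that comes from pairs within the upper, respectively lower, chain. It is nonnegative and at most the right side of \eqref{eq:cut}. Its jump at a body $k$ of that chain is $-m_k(x_k+o(1))$. So we may assume that $\tau_n^\pm$ converges locally uniformly to a continuous function $\tau^\pm$, with $d\tau^\pm=-x\,d\mu^\pm$. As $\mu$ has no atoms, $\tau^\pm$ tends to zero at $a$ and $b$.

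Short pairs within a chain have slope $O(\varepsilon)$ in the original plane. Hence the tensions of the chains satisfy $T^\pm/\lambda\to\tau^\pm$ locally uniformly. Lemma \ref{lem:density} gives $d\mu^\pm=\rho^\pm dx$ and $\tau^\pm=\kappa(\rho^\pm)^2$. Thus $2\kappa(\rho^\pm)'=-x$ wherever $\rho^\pm>0$, and
\[
\rho^\pm(x)=\frac{\max(c_\pm^2-x^2,0)}{4\kappa}
\]
for some $c_\pm\ge0$. By Lemma \ref{lem:apriori} and the normalization, $[a,b]=[-1,1]$ and, after a reflection, $c_+=1$.

We record a way of passing to the limit. Let $v_n\to v$ and $f_n\to f$ locally uniformly, where the $v_n$ are concave or convex and $f$ is continuous. Let $\chi$ be smooth, with $\chi'$ compactly supported in $(-1,1)$. Summing over the short pairs of one chain, we have
\begin{equation}\label{eq:limit}
\sum\omega_{ij}f_n(x_i)\big(v_n(x_j)-v_n(x_i)\big)\big(\chi(x_j)-\chi(x_i)\big)\longrightarrow\int\tau^\pm fv'\chi'\,dx .
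\end{equation}
Indeed, the left side is the integral in $t$ of a sum over $x_i<t<x_j$, in which $f_n(x_i)$ and the two difference quotients are multiplied by the weight $\omega_{ij}(x_j-x_i)$. These weights have total $\tau^\pm(t)+o(1)$ and concentrate on pairs that shrink to $t$. The difference quotients of $v_n$ are locally bounded, and over such pairs they tend to $v'(t)$ whenever this derivative exists. Dominated convergence gives \eqref{eq:limit}.

\medskip\noindent{\it Step 2: $c_-=1$.}
Suppose that $c_-<1$, and fix $t_0\in(c_-,1)$. Let $D$ be the distance in the $Y$ direction below a supporting line of $Y_n^+$ at $t_0$. Put $h=D(0)=\sum m_jD(q_j)$, so that $0<h\le C$. The function $1-D/h$ is linear on the plane. Denote its values at the bodies by $v_j$, and note that $\sum m_j|v_j|\le2$.

Along the upper graph, $D/h$ is a nonnegative convex function of $x$ that vanishes at $t_0$. Its integral against the masses of the upper chain is at most $1$. Since $\rho^+>0$ on $(-1,1)$, it is locally uniformly bounded. We may thus assume that the restriction of $1-D/h$ to this graph converges locally uniformly to a concave function $v$, with $v\le v(t_0)=1$.

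Use \eqref{eq:torque} with $g_i=\chi(x_i)$, where $\chi'$ is supported in the interior of a compact interval $I\subset(c_-,1)$. On the lower graph over $I$ we have $D\ge c$. So the lower chain has mass $M\le Ch$ in $I$. On the same part of the graph, $1-D/h$ and its slope are $O(1/h)$. There are four kinds of pairs.
\begin{itemize}
\item The pairs that are not short contribute $O(1/(\lambda\eta^3))$.
\item The short pairs joining the two chains contribute $O(\eta M/h)=O(\eta)$, by \eqref{eq:cross} applied at the lower body.
\item The short pairs in the lower chain contribute at most $CE(I)/(h\lambda)$. By Lemma \ref{lem:energy}(a) this is at most $C(M/h)(\sup_IT^-/L)^{1/2}$, which tends to zero.
\item The contribution of the short pairs in the upper chain tends to $\int\tau^+(xv'-v)\chi'\,dx$, by \eqref{eq:limit}.
\end{itemize}
Hence $xv'=v$ almost everywhere on $(c_-,1)$, and $v$ is a multiple of $x$ there. This is incompatible with the interior maximum $v(t_0)=1$.

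\medskip\noindent{\it Step 3: the equation for the width.}
We now have $\rho^\pm=\rho=R/(4\kappa)$ and $\tau^\pm=\tau=R^2/(16\kappa)$, where $R=1-x^2$. Take an upper body with $x_i\to0$, and let $\ell=\max(\varepsilon,1/L)$. By Lemma \ref{lem:density}, the lower chain has mass at least $c\ell$ within distance $2\ell$ of this body. Then \eqref{eq:cross} gives $\ell^{-2}\le CL$, and so $\varepsilon\ge cL^{-1/2}$. We may assume that $1/(\lambda\varepsilon^2)\to\beta\in[0,\infty)$, and we may apply Lemma \ref{lem:density} at the scale $\varepsilon$.

Consider an upper body with $x_i\to x\in(-1,1)$. In the variable $z=(x_j-x_i)/\varepsilon$, the weights $m_j/\varepsilon$ of the lower chain converge to $\rho(x)\,dz$. They give mass at most $CZ$ to $[-Z,Z]$ for every $Z\ge1$. Consequently
\[
\varepsilon^2\sum_{j\text{ lower}}\frac{m_j(Y_i-Y_j)}{r_{ij}^3}\longrightarrow
\int_{\mathbb R}\frac{\rho(x)W(x)\,dz}{(z^2+W(x)^2)^{3/2}}=\frac{2\rho(x)}{W(x)} .
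\]
Apply \eqref{eq:weak} to the linear function $Y$, taking $g$ to be a test function of $x$ on one chain and zero on the other. With \eqref{eq:limit} we get, in the sense of distributions,
\[
-\big(\tau(Y^\pm)'\big)'\pm\frac{2\beta\rho^2}{W}=\rho Y^\pm .
\]
Subtracting shows that $W$ satisfies \eqref{eq:W} with $B=4\beta/\kappa$. In particular $W$ is smooth, and this contradicts Lemma \ref{lem:ode}.
\end{proof}

Since $K$ contains the origin and a unit vector, it is not a point. Lemmas \ref{lem:fat} and \ref{lem:thin} therefore prove Proposition \ref{prop:circle}.

\section{Uniqueness of convex configurations}

We obtain Theorem \ref{thm:main} from Proposition \ref{prop:circle} in three steps.
\begin{enumerate}
\item We show that convex c.c.'s are strictly convex (Lemma \ref{lem:strict}).
\item We prove uniqueness and nondegeneracy by a single argument (Proposition \ref{prop:unique}).
\item We continue the regular polygon to all the masses satisfying \eqref{eq:hyp}.
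\end{enumerate}

\begin{lemma}\label{lem:strict}
Along an admissible sequence, convex c.c.'s are strictly convex for large $n$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, three bodies lie on one side of $K_n$. Let $x$ be a Euclidean coordinate along this side, and let $D_j$ be the distance of body $j$ from the line containing it. By \eqref{eq:support}, the function
\[
F(x)=\sum_{D_j>0}\frac{m_jD_j}{\big((x-x_j)^2+D_j^2\big)^{3/2}}
\]
has the same value at the three bodies. So at some point of the side
\[
0=F''(x)=3\sum_{D_j>0}m_jD_j\,\frac{4(x-x_j)^2-D_j^2}{\big((x-x_j)^2+D_j^2\big)^{7/2}} .
\]
We may assume that the side shrinks to a point $z$ of the unit circle. By (F), the bodies within a small distance $\eta$ of $z$ give nonnegative terms. The sum of the other terms converges to an integral over the part of the circle at distance $r>\eta$ from $z$. On the circle $D=r^2/2$, so the integrand is asymptotic to a positive multiple of $r^{-3}$ as $r\to0$. The integral is therefore positive for small $\eta$, a contradiction.
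\end{proof}

\begin{proposition}\label{prop:unique}
Along an admissible sequence, let $q$ and $q'$ be convex c.c.'s with the same masses and the same cyclic ordering. For large $n$ they are equivalent and nondegenerate.
\end{proposition}

\begin{proof}
Normalize both configurations, and reflect them if necessary so that the bodies are numbered counterclockwise. Divide $\mathbb R/\mathbb Z$ into consecutive arcs $A_i$ of lengths $m_i$, with midpoints $\theta_i$. By Proposition \ref{prop:circle}, after rotations, both $q_i$ and $q_i'$ equal $(\cos2\pi\theta_i,\sin2\pi\theta_i)+o(1)$, uniformly in $i$. Applying to $q'$ a dilation and a rotation that tend to the identity, we arrange that the two multipliers $\lambda$ agree and that $\sum m_i\,q_i\times q_i'=0$. Put $\xi=q'-q$.

Orient each pair $e=ij$ counterclockwise along a shortest arc of $\mathbb R/\mathbb Z$, and let $\theta_e$ be the length of that arc. For a function $g$ of the bodies write $g_e=g_j-g_i$ and $\bar g=(g_i+g_j)/2$. Then $(fg)_e=\bar fg_e+f_e\bar g$. We also write
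\[
r=|q_e|,\qquad r'=|q'_e|,\qquad t_e=q_e/r,\qquad \langle G\rangle=\frac1\lambda\sum_em_im_jG_e .
\]
By (F), the following hold uniformly over all pairs. The angle between $q_e$ and $q_e'$ tends to zero. The products $t_e\cdot\bar q$ and $t_e\cdot\overline{q'}$ tend to zero. Finally, $t_e=q_i^\perp+O(r)+o(1)$.

Let $M_e$ be the average of the derivative of $z\mapsto z/|z|^3$ over the segment from $q_e$ to $q_e'$. Then
\begin{equation}\label{eq:M}
M_e=w\big(\Id-3t_et_e^T+o(1)\big),\qquad
w=\int_0^1\frac{dt}{((1-t)r+tr')^3}=\frac{r+r'}{2r^2r'^2}.
\end{equation}
Put $b=(r+r')(r^{-2}+r'^{-2})$. We have
\begin{equation}\label{eq:weights}
wr^2\le b,\qquad r^{-1}\le b,\qquad r^{-2},\,r'^{-2}\le(2wb)^{1/2},\qquad |wr-r^{-2}|\le2w|\xi_e| .
\end{equation}
For $u\in(\mathbb R^2)^n$ define
\[
|u|_m^2=\sum m_i|u_i|^2,\qquad \|u\|^2=\langle w|u_e|^2\rangle,\qquad N(u)^2=\big\langle b\,\overline{|u|^2}\big\rangle .
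\]

Suppose that the proposition fails along a subsequence. If $\xi\ne0$, set $u=\xi/|\xi|_m$. If $\xi=0$ and $q$ is degenerate, let $u$ be a unit vector in the kernel of the linearization, orthogonal to the rotation for the mass inner product. In both cases $|u|_m=1$, $\sum m_i\,q_i\times u_i=0$, and
\begin{equation}\label{eq:linear}
\langle M_eu_e\cdot v_e\rangle=\sum m_i\,u_i\cdot v_i\qquad\text{for all }v\in(\mathbb R^2)^n .
\end{equation}
This follows by subtracting, or differentiating, the vector form of \eqref{eq:weak}:
\begin{equation}\label{eq:vector}
\langle r^{-3}q_e\cdot v_e\rangle=\sum m_i\,q_i\cdot v_i .
\end{equation}

\medskip\noindent{\it Step 1: bounds.}
Add \eqref{eq:vector} and the same identity for $q'$, with $v_i=|u_i|^2(q_i+q_i')$. Here
\[
v_e=\overline{|u|^2}\,(q_e+q_e')+2(\bar u\cdot u_e)(\bar q+\overline{q'}).
\]
The first term contributes $(1+o(1))N(u)^2$. Since $\bar q+\overline{q'}$ has component $o(1)$ along $q_e$ and $q'_e$, the second contributes $o(1)\|u\|N(u)$, by \eqref{eq:weights}. Thus
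\begin{equation}\label{eq:hardy}
N(u)\le C+o(1)\|u\| .
\end{equation}
The same computation with $v=q+q'$ gives $\langle b\rangle\le C$.

The matrices $M_e$ are indefinite, so we test \eqref{eq:linear} with a vector whose tangential component is reversed. Let $v_i=S_iu_i$, where $S_i=2q_iq_i^T-\Id$. Fix a small $\eta$. For $r\le\eta$, the matrix $\bar SM_e/w$ is close to the symmetric matrix with eigenvalue $1$ in the radial direction and $2$ in the tangential direction. Hence $M_eu_e\cdot\bar Su_e\ge\frac12w|u_e|^2$. The pairs with $r>\eta$ contribute $O(1/\lambda)$, both to \eqref{eq:linear} and to $\|u\|^2$. Since $|S_e|\le Cr$, we obtain
\[
\tfrac12\|u\|^2\le C+C\langle wr|u_e||\bar u|\rangle\le C+C\|u\|N(u).
\]
Together with \eqref{eq:hardy}, this gives $\|u\|+N(u)\le C$. By \eqref{eq:weights} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bounds}
\langle wr|u_e|\rangle+\langle r^{-2}|u_e|\rangle+\big\langle r^{-1}\overline{|u|}\big\rangle\le C,
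\qquad \|\xi\|=|\xi|_m\|u\|\to0 .
\end{equation}

\medskip\noindent{\it Step 2: compactness.}
There is $\alpha\in(0,1/2)$ such that, for large $n$, $\theta_e\ge n^{-\alpha}$ implies $r,r'\le7\theta_e$. Otherwise, along a subsequence, there would be arcs of mass $(1+o(1))\theta_e=n^{-o(1)}$ and length greater than $7\theta_e$, contrary to Proposition \ref{prop:circle}. For these pairs $w\ge(7\theta_e)^{-3}$.

Regard $u$ as the function on $\mathbb R/\mathbb Z$ that equals $u_i$ on $A_i$. The arcs $A_i$ have length $o(n^{-\alpha})$, so $\|u\|\le C$ implies
\[
\int_{2n^{-\alpha}}^{1/2}\int_0^1\frac{|u(\theta+t)-u(\theta)|^2}{t^3}\,d\theta\,dt\le CL .
\]
Bounds of this kind give compactness, as in \cite{BBM}. In terms of Fourier coefficients it reads
\[
\sum_k|\hat u_k|^2\int_{2n^{-\alpha}}^{1/2}\frac{\sin^2\pi kt}{t^3}\,dt\le CL .
\]
The integral is at least $ck^2L$ if $|k|\le n^{\alpha/2}$, and at least $cn^\alpha$ otherwise. Thus $\sum_{|k|\ge k_0}|\hat u_k|^2\le C/k_0^2+o(1)$ for each $k_0\ge1$. Along a subsequence, $u$ converges in $L^2$ to a nonzero function $u_\infty$, which we view as a function on the unit circle.

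\medskip\noindent{\it Step 3: the limit equation.}
Let $\Psi$ be a smooth vector field on the plane. Let $\partial$ denote differentiation along the vector field $z^\perp$, and put
\[
Z(z)=\big(\Id-3z^\perp(z^\perp)^T\big)\,\partial\Psi(z).
\]
We evaluate these fields at the $q_i$ and set $g=u\cdot\partial Z$. For $r\le\eta$, we have
\[
\frac{\Psi_e}{r}=\partial\Psi(q_i),\qquad \frac{Z_e}{r}=\partial Z(q_i),\qquad \frac{q_i\times q_j}{r}=1
\]
up to errors $O(\eta)+o(1)$. The effect of these errors is controlled by \eqref{eq:bounds}, and the pairs with $r>\eta$ are negligible. Therefore
\begin{align*}
\langle M_eu_e\cdot\Psi_e\rangle
&=\langle wr\,u_e\cdot\bar Z\rangle+o(1)\\
&=\langle r^{-3}(q_i\times q_j)\,u_e\cdot\bar Z\rangle+o(1)\\
&=-\langle r^{-3}(q_i\times q_j)\,\bar u\cdot Z_e\rangle+o(1)\\
&=-\langle r^{-1}\bar g\rangle+o(1).
\end{align*}
The first line uses \eqref{eq:M}. In the second, replacing $wr$ by $r^{-2}$ costs at most $C\|u\|\,\|\xi\|$, by \eqref{eq:weights}. The third is \eqref{eq:torque} applied to the numbers $u_i\cdot Z(q_i)$.

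Now use \eqref{eq:vector} with $v_i=g_iq_i$:
\[
\langle r^{-1}\bar g\rangle+\langle r^{-2}(t_e\cdot\bar q)\,g_e\rangle=\sum m_ig_i|q_i|^2 .
\]
Since $|g_e|\le C|u_e|+Cr\overline{|u|}$ and $t_e\cdot\bar q\to0$, the second term tends to zero. So \eqref{eq:linear} gives $\sum m_i\,u_i\cdot(\Psi+\partial Z)(q_i)\to0$. Let $\mathbf n$ and $\mathbf t$ be the outer normal and the tangent of the unit circle, and let primes now denote derivatives in arclength. We have shown that, in the sense of distributions,
\[
\big((\Id-3\mathbf t\mathbf t^T)u_\infty'\big)'+u_\infty=0 .
\]
With $u_\infty=\phi\,\mathbf n+\psi\,\mathbf t$ this becomes
\[
\phi''+\psi'+3\phi=0,\qquad \phi'+2\psi''=0 .
\]
The first equation shows that $\phi$ has mean zero. The second then gives $\psi'=-\phi/2$, and hence $\phi''+\frac52\phi=0$. As $5/2$ is not the square of an integer, $\phi=0$ and $\psi$ is constant. The condition $\sum m_i\,q_i\times u_i=0$ forces $\psi=0$. This contradicts $u_\infty\ne0$.
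\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are $\delta\in(0,1)$ and $n_0$ such that, when $n\ge n_0$ and \eqref{eq:hyp} holds, every normalized convex c.c. has the following properties:
\begin{enumerate}
\item its convex hull contains the disc $|z|\le1/2$, and $\lambda\le L$;
\item it is strictly convex and nondegenerate;
\item it is equivalent to every convex c.c. with the same masses and cyclic ordering.
\end{enumerate}
Otherwise, taking $\delta=1/k$ and $n_0=k$ for $k=2,3,\dots$ would produce an admissible sequence contradicting Proposition \ref{prop:circle}, Lemma \ref{lem:strict} or Proposition \ref{prop:unique}.

It remains to prove existence. Fix $n\ge n_0$ and a cyclic ordering. The positive masses of total $1$ that satisfy \eqref{eq:hyp} form a convex set $\mathcal M$. Let $\mathcal E\subset\mathcal M$ be the set of masses that admit a convex c.c. with this ordering. It contains the equal masses, by the regular polygon. It is open in $\mathcal M$, by property 2 and the implicit function theorem.

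To see that $\mathcal E$ is closed in $\mathcal M$, let masses in $\mathcal E$ converge to a point of $\mathcal M$. Their normalized c.c.'s have $U\le\lambda\le L$, and hence $r_{ij}\ge m_im_j/L$. A subsequence therefore converges to a c.c. The limit is not collinear, by property 1, and its bodies lie on the boundary of their hull in the given order. Thus $\mathcal E=\mathcal M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
There are $(n-1)!/2$ cyclic orderings. The part of the simplex where \eqref{eq:hyp} fails has relative volume at most $n(1-n^{\delta-1})^{n-1}\le n\exp(-n^\delta/2)$. For equal masses, the regular polygon realizes every ordering.
\end{proof}

\section{Non-uniqueness for five or more bodies}

We construct the examples by adding small masses to a c.c., following the method of Xia \cite{Xia91} and Moeckel \cite{Moeckel}. In this section $\lambda=1$ and the total mass is not normalized. A massless body is in equilibrium with a c.c. $q$ exactly at the critical points of
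\[
\Phi(z)=\frac{|z|^2}{2}+\sum_j\frac{m_j}{|z-q_j|}.
\]

\begin{definition}
Let $q$ be a nondegenerate c.c. which, together with its masses, is symmetric about the $y$ axis. A critical point $P$ of $\Phi$ on this axis is a {\it good apex} if it is higher than all the bodies, forms a strictly convex polygon with them, and the numbers $a=\Phi_{xx}(P)$, $b=\Phi_{yy}(P)$, $c=\Phi_{xxy}(P)$ satisfy
\[
a>0,\qquad b<8a,\qquad b\ne0,\qquad b\ne a,\qquad c<0 .
\]
\end{definition}

\begin{lemma}\label{lem:split}
Let $P$ be a good apex of $q$, and let $\varepsilon>0$ be small. One can add near $P$ either one or two bodies of mass $\varepsilon^3$, moving the old bodies slightly, so as to obtain a symmetric, nondegenerate, strictly convex c.c. If two bodies are added, the new c.c. has a good apex at distance $O(\varepsilon^2)$ from their midpoint.
\end{lemma}

\begin{proof}
We use the implicit function theorem modulo rotations, as in Section 2, with the rotation fixed symmetrically and the extra term in the equations of the old bodies. For one new body, the Jacobian at $\varepsilon=0$ is block triangular. Its diagonal blocks are the Jacobian at $q$ and $\operatorname{diag}(a,b)$.

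For two new bodies, write their positions as $z\pm\varepsilon\zeta$. Take the half-sum of their equations, and their difference divided by $2\varepsilon$. The system is smooth at $\varepsilon=0$, where these two equations become
\[
\nabla\Phi(z)=0,\qquad D^2\Phi(z)\zeta=\frac{\zeta}{4|\zeta|^3}.
\]
They are solved by $z=P$ and $\zeta=(d,0)$, with $d^3=1/(4a)$. The additional diagonal block is $\operatorname{diag}(3a,b-a)$. In both cases we obtain a nondegenerate c.c., which is symmetric by local uniqueness. It is strictly convex, because the top vertex $P$ is either slightly moved or replaced by a short horizontal side.

Let the new pair be at $(\pm X,y_1)$, so that $\varepsilon^3/X^3\to4a$. Let $\widetilde\Phi$ be the function $\Phi$ formed with the displaced old bodies. It is even in $x$, and the vertical equation of the pair is $\widetilde\Phi_y(X,y_1)=0$. Hence $\widetilde\Phi_y(0,y_1)=-(c/2+o(1))X^2$. The potential $\Phi^\varepsilon$ of the whole new configuration therefore satisfies
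\[
X^{-2}\,\Phi^\varepsilon_y(0,y_1+X^2v)\longrightarrow-\frac c2+(b-8a)v,
\]
uniformly for bounded $v$. So it has a critical point $P'=(0,y_1+X^2v)$ with $v\to v_0=c/(2(b-8a))>0$. At $P'$,
\[
\Phi^\varepsilon_{xx}\to17a,\qquad \Phi^\varepsilon_{yy}\to b-8a<0,\qquad \Phi^\varepsilon_{xxy}\to c-96av_0<0 .
\]
The point $P'$ lies above the new pair, and the sides joining it to the pair have slopes $\pm Xv\to0$. The adjacent sides have slopes bounded away from zero. Thus the enlarged polygon is strictly convex, and $P'$ is a good apex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Start with two masses $1/2$ at $(\pm1/2,0)$. At the equilateral point $P=(0,\sqrt3/2)$ we have
\[
a=\frac34,\qquad b=\frac94,\qquad c=-\frac{3\sqrt3}{8},
\]
so $P$ is a good apex. Adding a pair by Lemma \ref{lem:split}, we obtain an isosceles trapezoid with a good apex $P'$. Here $d^3=1/3$.

This trapezoid has a second good apex. Indeed,
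\[
\varepsilon^{-1}\Phi^\varepsilon_y(0,y_1+\varepsilon v)\longrightarrow bv-\frac{2v}{(d^2+v^2)^{3/2}} .
\]
The limit has a simple positive zero $v_1$, determined by $(d^2+v_1^2)^{3/2}=8/9$. Let $P''$ be the corresponding critical point, and put
\[
\gamma=\frac{d^2}{d^2+v_1^2}=\Big(\frac38\Big)^{2/3}\in\Big(\frac12,\frac35\Big).
\]
At $P''$,
\[
\Phi^\varepsilon_{xx}\to a''=\frac{27\gamma-6}{4},\qquad
\Phi^\varepsilon_{yy}\to b''=\frac{27(1-\gamma)}{4},\qquad
\varepsilon\,\Phi^\varepsilon_{xxy}\to\frac{2v_1(3-15\gamma)}{(d^2+v_1^2)^{5/2}}<0,
\]
and $0<a''<b''<8a''$. Since $\gamma>1/2$, the sides joining $P''$ to the pair have limiting inclination less than $45^\circ$. The legs of the trapezoid have limiting inclination $60^\circ$. Hence $P''$ is a good apex for small $\varepsilon$, and $P''\ne P'$.

Fix such an $\varepsilon$. Starting separately from $P'$ and from $P''$, add $\lfloor(n-4)/2\rfloor$ pairs in succession by Lemma \ref{lem:split}. If $n$ is odd, add one more body at the end. At each stage use the same, sufficiently small, mass in both constructions. We obtain two nondegenerate strictly convex c.c.'s with the same masses, the same cyclic ordering, and $\lambda=1$.

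An equivalence between them would be an isometry. However, the fifth body is close to $P'$ in one and to $P''$ in the other, so its distances from the first body differ. The two c.c.'s are therefore inequivalent. By nondegeneracy, both persist for all nearby masses.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACS} A. Albouy, H. E. Cabral and A. A. Santos, Some problems on the classical $n$-body problem, {\it Celestial Mech. Dynam. Astronom.} 113 (2012), 369--375.

\bibitem{AFS} A. Albouy, Y. Fu and S. Sun, Symmetry of planar four-body convex central configurations, {\it Proc. R. Soc. A} 464 (2008), 1355--1365.

\bibitem{AK} A. Albouy and V. Kaloshin, Finiteness of central configurations of five bodies in the plane, {\it Ann. of Math.} 176 (2012), 535--588.

\bibitem{Andrews} B. Andrews, Classification of limiting shapes for isotropic curve flows, {\it J. Amer. Math. Soc.} 16 (2003), 443--459.

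\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, Another look at Sobolev spaces, in {\it Optimal Control and Partial Differential Equations}, IOS Press, 2001, 439--455.

\bibitem{Buck} G. Buck, The collinear central configuration of $n$ equal masses, {\it Celestial Mech. Dynam. Astronom.} 51 (1991), 305--317.

\bibitem{CH12} K.-C. Chen and J.-S. Hsiao, Convex central configurations of the $n$-body problem which are not strictly convex, {\it J. Dynam. Differential Equations} 24 (2012), 119--128.

\bibitem{CH18} K.-C. Chen and J.-S. Hsiao, Strictly convex central configurations of the planar five-body problem, {\it Trans. Amer. Math. Soc.} 370 (2018), 1907--1924.

\bibitem{CHR} J. M. Cors, G. R. Hall and G. E. Roberts, Uniqueness results for co-circular central configurations for power-law potentials, {\it Physica D} 280--281 (2014), 44--47.

\bibitem{HM} M. Hampton and R. Moeckel, Finiteness of relative equilibria of the four-body problem, {\it Invent. Math.} 163 (2006), 289--312.

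\bibitem{MB} W. D. MacMillan and W. Bartky, Permanent configurations in the problem of four bodies, {\it Trans. Amer. Math. Soc.} 34 (1932), 838--875.

\bibitem{MZ} M. Moczurad and P. Zgliczy\'nski, Central configurations in planar $n$-body problem with equal masses for $n=5,6,7$, {\it Celestial Mech. Dynam. Astronom.} 131 (2019), article 46.

\bibitem{Moeckel} R. Moeckel, Relative equilibria with clusters of small masses, {\it J. Dynam. Differential Equations} 9 (1997), 507--533.

\bibitem{Moulton} F. R. Moulton, The straight line solutions of the problem of $n$ bodies, {\it Ann. of Math.} 12 (1910), 1--17.

\bibitem{San} M. Santoprete, On the uniqueness of co-circular four body central configurations, {\it Arch. Ration. Mech. Anal.} 240 (2021), 971--985.

\bibitem{Tomar} T. S. Tomar, Uniqueness of four-body convex central configurations for all masses, arXiv:2609.35632 (2026).

\bibitem{Woerner} K. D. Woerner, The $N$-gon is not a local minimum of $U^2I$ for $N\ge7$, {\it Celestial Mech. Dynam. Astronom.} 49 (1990), 413--421.

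\bibitem{Xia91} Z. Xia, Central configurations with many small masses, {\it J. Differential Equations} 91 (1991), 168--179.

\bibitem{Xia04} Z. Xia, Convex central configurations for the $n$-body problem, {\it J. Differential Equations} 200 (2004), 185--190.

\bibitem{Xiao} K. Xiao, Uniqueness of convex central configurations in the planar $(1+4)$-body problem, arXiv:2610.04563 (2026).

\end{thebibliography}

\end{document}
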